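\documentclass[a4paper,11pt]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\title{Clustered $t$-colorings of graphs with no odd $K_t$-minor}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We prove that every graph with no odd $K_t$-minor has a vertex-coloring with $t$ colors in which the size of every monochromatic component is bounded by a function of $t$. This improves the bound of $2t-2$ colors due to Steiner, at the price of larger components. Since $t-1$ colors are necessary, the number of colors is optimal up to an additive error of one.
\end{abstract}
\maketitle

\section{Introduction}

\textbf{Preliminaries and Notation.} Graphs are finite and simple, and $[k]:=\{1,\ldots,k\}$. For a vertex set $S$, let $N(S)$ be the set of its neighbors outside $S$, and let $N[S]:=S\cup N(S)$. A vertex set is \emph{connected} or \emph{bipartite} if it induces such a graph. If $B$ is a block of a graph $F$ and $v\in V(B)$, the \emph{branch at $v$} is the component of $F-E(B)$ containing $v$. Colorings need not be proper. A coloring has \emph{clustering} $c$ if every monochromatic connected set has at most $c$ vertices.

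A \emph{$K_t$-expansion} consists of $t$ disjoint trees and an edge between any two of them. It is \emph{odd} if the trees have proper $2$-colorings which make all the connecting edges monochromatic. A graph has an \emph{(odd) $K_t$-minor} if it contains an (odd) $K_t$-expansion.
\medskip

Hadwiger conjectured that graphs with no $K_t$-minor are properly $(t-1)$-colorable. Gerards and Seymour proposed a stronger statement.

\begin{conjecture}[Odd Hadwiger's conjecture, see \cite{JT}]
Every graph with no odd $K_t$-minor is properly $(t-1)$-colorable.
\end{conjecture}

This holds for $t\le4$ by a theorem of Catlin~\cite{Catlin}. For large $t$ it was disproved by K\"uhn, Sauermann, Steiner and Wigderson~\cite{KSSW}, and Hadwiger's conjecture has since been disproved as well~\cite{OpenAI}.

The situation is different for clustered colorings. Dujmovi\'c, Esperet, Morin and Wood~\cite{DEMW} showed that graphs with no $K_t$-minor are $(t-1)$-colorable with clustering depending only on $t$. Fewer colors do not suffice~\cite{EKKOS}. For graphs with no odd $K_t$-minor, Steiner~\cite{Steiner} obtained $2t-2$ colors and clustering $\lceil(t-2)/2\rceil$. Wood~\cite{Wood} recently reduced the clustering to $2$ with the same number of colors, and conjectured that $t-1$ colors suffice. We come within one color of the lower bound.

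\begin{theorem}\label{thm:main}
For every $t\ge3$ there is an integer $c$ such that every graph with no odd $K_t$-minor has a $t$-coloring with clustering $c$.
\end{theorem}

Thus the least number of colors which guarantees bounded clustering is $t-1$ or $t$. We do not decide between these two values. Our clustering bound is large, and we do not make it explicit. Table~\ref{table} lists the earlier results.

\begin{table}[h]
\centering
\begin{tabular}{|ccc|}\hline
&number of colors&clustering\\\hline\hline
Kawarabayashi~\cite{Kawa}&$496t$&$f_1(t)$\\
Kang and Oum~\cite{KO}&$10t-13$&$f_2(t)$\\
Liu and Wood~\cite{LW}&$8t-12$&$f_3(t)$\\
Steiner~\cite{Steiner}&$2t-2$&$\lceil(t-2)/2\rceil$\\
Wood~\cite{Wood}&$2t-2$&$2$\\
this paper&$t$&$f_4(t)$\\\hline
\end{tabular}
\caption{Clustered colorings of graphs with no odd $K_t$-minor.}\label{table}
\end{table}

The main new ingredient is Lemma~\ref{lem:hubs}: in a minimal counterexample, only few disjoint non-bipartite connected sets are adjacent to the same $t-2$ vertices. We spend one color on a side of the remaining bipartite parts, and use the same color to cut long monochromatic components in surfaces.

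Several other ideas are borrowed. Curtains, the contraction of thin sets, and the use of islands to keep sets thin come from~\cite{DEMW}. For islands see also~\cite{DN,EO}. Our recursion with hitting sets is modeled on Illingworth, Scott and Wood~\cite{ISW}, and our coloring procedure for bounded treewidth on Liu and Wood~\cite{LW,LWq}.

\section{Proof of Theorem~\ref{thm:main}}

By Catlin's theorem we may fix $t\ge5$. A quantity is \emph{bounded} if it has an upper bound depending only on $t$, and \emph{many} means more than a sufficiently large bound of this kind. The constant $c$ is chosen last, and no other bound depends on it. We start with two known tools.

\begin{lemma}[Geelen, Gerards, Reed, Seymour and Vetta~\cite{GGRSV}]\label{lem:geelen}\leavevmode
\begin{enumerate}
\item Given a vertex set $S$ of a graph and $k\ge1$, there are either $k$ disjoint odd paths with both ends in $S$, or at most $2k-2$ vertices meeting all such paths.
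\item There is $h=h(t)\ge20t$ with the following property. If $G$ has a $K_h$-expansion but no odd $K_t$-minor, then for some $X$ with $|X|<8t$, the unique block of $G-X$ meeting all trees of the expansion that avoid $X$ is bipartite.
\end{enumerate}
\end{lemma}

An \emph{island} is a non-empty vertex set $I$ in which each vertex has at most three neighbors outside~$I$.

\begin{lemma}[cf.~\cite{DEMW,DN}]\label{lem:island}
For every $g$ there is $\kappa_g$ such that, in a graph of Euler genus at most $g$, every set $\Omega$ with $|\Omega|>\kappa_g|N(\Omega)|$ contains an island of size at most $\kappa_g$.
\end{lemma}
\begin{proof}
If $|\Omega|\le\kappa_g$, then $N(\Omega)=\emptyset$ and $\Omega$ is an island. Otherwise, for large $\kappa_g$, the separator theorem~\cite{GHT} lets us delete at most $|\Omega|/10$ vertices from $\Omega$ so that all components have size at most $\kappa_g$. If no component contains an island, we can dismantle each one vertex by vertex, always removing a vertex with four edges leaving the current set. These edges are distinct. So $N[\Omega]$ spans at least $3.6|\Omega|>3|N[\Omega]|+3g$ edges, contrary to Euler's formula.
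\end{proof}

We prove a stronger statement, which gives Theorem~\ref{thm:main} for $Y=\emptyset$.

\begin{theorem}\label{thm:ext}
There is $c=c(t)$ such that the following holds. Let $G$ have no odd $K_t$-minor, and let $Y\subseteq V(G)$ with $|Y|\le t-2$. Every coloring $Y\to[t]$ extends to a $t$-coloring of $G$ which has clustering $c$ on $G-Y$ and no monochromatic edge between $Y$ and $G-Y$.
\end{theorem}

From now on, $(G,Y)$ is a counterexample with $|V(G)\setminus Y|$ minimum.

\begin{lemma}\label{lem:red}
Let $\emptyset\ne S\subseteq V(G)\setminus Y$.
\begin{enumerate}
\item If $S\ne V(G)\setminus Y$, then $|N(S)|\ge t-1$.
\item If $|N(S)|\le t-2$, then $S$ is not bipartite. If $|N(S)|=t-1$ and $x\in N(S)$, then $S\cup\{x\}$ is not bipartite.
\item If $|S|\le c$, then some vertex of $S$ has at least $t$ neighbors outside $S$.
\end{enumerate}
\end{lemma}
\begin{proof}
Color $G-S$ by minimality. If a statement fails, we can color $S$ with clustering $c$ and no monochromatic edge to $N(S)$. For (1), apply minimality to $(G[N[S]],N(S))$. For (2), use two colors missing on $N(S)$ if possible. Otherwise $N(S)$ has $t-1$ distinct colors, and we color $S\cup\{x\}$ properly with the missing color and the color of $x$. For (3), give each vertex a color missing on its neighbors outside $S$.
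\end{proof}

\medskip\noindent\textbf{Parity.}
A \emph{link} is a pair of paths with the same ends and different parities. In a $2$-connected non-bipartite graph, any two vertices are joined by a link. We will construct odd minors as follows.

\smallskip
$(\ast)$ \emph{Suppose that any two of $t$ disjoint properly $2$-colored trees are joined by a monochromatic edge or by a link. If the interiors of the links avoid the trees and each other, then there is an odd $K_t$-minor.}
\smallskip

Indeed, for one of the two paths of a link, extending a tree along the path leaves the last edge monochromatic.

Let $|A|=t-2$. An \emph{$A$-pair} consists of two disjoint properly $2$-colored trees in $G-A$, joined by a monochromatic edge, such that every $a\in A$ has two neighbors of equal color, one in each tree. For example, an odd path in $G-A$ with both ends complete to $A$ forms an $A$-pair.

\begin{lemma}\label{lem:pairs}
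There are no $t^2$ disjoint $A$-pairs.
\end{lemma}
\begin{proof}
An $A$-pair provides a link between any $a,a'\in A$: go from $a$ into the first tree, and reach $a'$ either from this tree or through the monochromatic edge and the second tree. Apply $(\ast)$ to the two trees of one pair and the vertices of $A$, each colored like its two neighbors in that pair.
\end{proof}

\begin{lemma}\label{lem:pendant}
For every $Z\subseteq V(G)$ the following hold, with bounds depending only on $t$ and $|Z|$.
\begin{enumerate}
\item Let $Q\subseteq V(G)\setminus Z$ be connected or empty. Let $S_1,\ldots,S_m\subseteq V(G)\setminus Z$ be disjoint, connected and non-bipartite, with $|S_i\cap Q|\le1$ and $N(S_i\setminus Q)\subseteq S_i\cup Z$. Then $m$ is bounded.
\item If $B$ is a bipartite block of $G-Z$, there is a bounded set $Z'\supseteq Z\cup Y$ such that all components of $G-Z'$ meeting $B$ are bipartite.
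\end{enumerate}
\end{lemma}
\begin{proof}
(1) We may assume that all $S_i$ avoid $Y$. Let $B_i$ be a non-bipartite block of $G[S_i]$. Keeping $B_i$ and $S_i\cap Q$, shrink $S_i$ to a single component of $S_i\setminus Q$ together with $S_i\cap Q$. Call the vertices of $Z$ and the set $Q$ \emph{terminals}. A vertex of $Z$ is \emph{attached at} $v\in V(B_i)$ if it has a neighbor outside $Q$ in the branch of $G[S_i]$ at $v$. The terminal $Q$ is attached at $v$ if it meets this branch. A terminal attached only at $v$ is \emph{private} to $v$. Two terminals attached at distinct vertices have a link through $S_i$.

Choose distinct $u,v\in V(B_i)\setminus Q$ such that $u$ has at least as many private terminals as $v$. By Lemma~\ref{lem:red}(1) and Menger's theorem, there are $t-1$ paths from $v$ to $N(S_i\setminus Q)$, disjoint apart from $v$. They end in distinct terminals, each attached at the last vertex of $B_i$ on its path. Hence two of these terminals have a link unless both are private to $v$, and at most one is private to $u$. Pair all but one of those private to $v$ with distinct further terminals private to $u$. We obtain $t-1$ disjoint sets of one or two terminals, any two of which have a link through $S_i$.

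If $m$ is large, the same $t-1$ sets arise for $2t^2$ indices. For each such index, $S_i\setminus Q$ is connected and adjacent to all chosen terminals. Use separate indices to connect each pair of terminals into a tree, to provide each link, and to provide a $t$-th tree. If $Q$ is a chosen terminal, first prune a spanning tree of $Q$ until it meets exactly $t^2$ of these sets $S_i$. Then use the sets it avoids for the links not ending in $Q$, and the sets it meets for all other purposes. Color the first $t-1$ trees so that each has a monochromatic edge to the last one. Now $(\ast)$ gives a contradiction.

(2) By (1) with $Q=V(B)$, boundedly many vertices of $B$ have a non-bipartite branch in $G-Z$. Add them to $Z\cup Y$.
\end{proof}

A \emph{$Z$-hub} is a connected non-bipartite subset of $V(G)\setminus Z$ adjacent to every vertex of $Z$.

\begin{lemma}\label{lem:hubs}
If $t-2\le|Z|\le h$, then the number of disjoint $Z$-hubs is bounded.
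\end{lemma}
\begin{proof}
We use downward induction on $|Z|$. Suppose there are many disjoint $Z$-hubs.

If $|Z|=h$, adding one hub to each vertex of $Z$ gives a $K_h$-expansion. Take $X$ from Lemma~\ref{lem:geelen}(2). The hubs avoiding $X$ show that $Z\setminus X$ lies in one block $B$ of $G-X$, which is therefore bipartite. All these hubs meet $B$. By Lemma~\ref{lem:pendant}(2), one of them is bipartite, a contradiction.

Now let $|Z|<h$, and fix $A\subseteq Z$ of size $t-2$. In each hub fix a properly $2$-colored spanning tree and a neighbor of each $a\in A$. Keep many hubs for which the color of this neighbor depends only on $a$. When enlarging a hub, we extend its colored tree. Then two disjoint hubs and a link between them contain an $A$-pair. We need the following observation.

\smallskip
$(\dagger)$ \emph{Let $Q\subseteq V(G)\setminus Z$ be connected, and fix an edge from $Q$ to each of many disjoint $Z$-hubs avoiding $Q$. Then $Q$ contains a long sequence $Q_1,Q_2,\ldots$ of disjoint connected sets, consecutive ones adjacent, each incident with one of the fixed edges.}
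\smallskip

To see this, take a minimal tree consisting of the fixed edges and edges of $G[Q]$. A vertex $x$ of large degree has paths to many hubs, disjoint apart from $x$. This gives many disjoint $(Z\cup\{x\})$-hubs, contrary to induction. So the tree has a path with many branching vertices. Cut it into subpaths with one such vertex each, and add to each a path towards a leaf. This proves~$(\dagger)$.

By Lemma~\ref{lem:pendant}(1) with $Q=\emptyset$, many hubs lie in one component of $G-Z$. Enlarge them to a partition of this component. Its adjacency graph has a long path or a vertex of large degree. Using $(\dagger)$ in the latter case, we obtain many disjoint hubs $H_1,\ldots,H_m$, consecutive ones adjacent. Enlarge these to a partition of the component.

Choose a non-bipartite block of each $G[H_i]$. Call a vertex of this block an \emph{exit} if its branch in $G[H_i]$ is adjacent to another $H_j$. If there is only one exit $v$, let $S_i$ consist of $v$ and all branches other than the one at $v$. Deleting all the sets $S_i\setminus\{v\}$ leaves the component connected. So by Lemma~\ref{lem:pendant}(1), all but boundedly many $H_i$ have two exits.

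Consider such an $H_i$ with $1<i<m$. We can choose two exits whose branches are adjacent to distinct hubs $H_{i'}$ and $H_j$, where $i'\in\{i-1,i+1\}$. Then $H_i$ provides a link between these two hubs, and $H_{i'}\cup H_i\cup H_j$ contains an $A$-pair. By Lemma~\ref{lem:pairs}, there are no $t^2$ disjoint triples $\{i',i,j\}$. Hence many triples have the same $j$ and are otherwise disjoint.

Apply $(\dagger)$ to $H_j$ and the last edges of their links, and let $H_{i_\ell}$ be the hub corresponding to $Q_\ell$. Then $H_{i_\ell}$ provides a link between $H_{i'_\ell}$ and $Q_\ell\cup Q_{\ell+1}\cup H_{i_{\ell+1}}$. The odd values of $\ell$ give many disjoint $A$-pairs, a contradiction.
\end{proof}

\begin{lemma}\label{lem:block}
Let $|A|=t-3$ and $x,x'\notin A$. Suppose that $G-(A\cup\{x,x'\})$ has $t^2$ disjoint odd paths, each from a vertex complete to $A\cup\{x\}$ to a vertex complete to $A\cup\{x'\}$.
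\begin{enumerate}
\item The paths and $x,x'$ lie in a bipartite block $B$ of $G-A$.
\item Let $\partial B$ consist of the vertices of $B$ which lie in $Y$ or are cut vertices of $G-A$. The branch at each vertex of $\partial B$ meets $Y$.
\item For fixed $A$, the union $Z_A$ of the sets $\partial B$ over all blocks arising in this way is bounded.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By Lemma~\ref{lem:pairs}, $x\ne x'$. The given paths $P_i$ extend to odd $x$--$x'$ paths, whose union $\Theta$ is bipartite and lies in a block $B$. If $B$ is not bipartite, it contains an even $x$--$x'$ path. Some subpath of it meets $\Theta$ only in its ends and violates the bipartition of $\Theta$. This gives a link between $x$ and $x'$ which meets at most two of the given paths, say $P_1,P_2$.

Color the trees $x+P_3$, $x'+P_4$ and $P_5$ so that $P_5$ has monochromatic edges to $x$ and $x'$. Each $a\in A$ has neighbors of both colors in each of these trees. The remaining paths provide links between the vertices of $A$, so $(\ast)$ gives a contradiction.

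(2) Apply Lemma~\ref{lem:red}(1) to the branch at a cut vertex, with that vertex removed.

(3) If $|\partial B|\le2$, then $V(B)\setminus\partial B$ violates Lemma~\ref{lem:red}(2). So $3\le|\partial B|\le t-2$ by (2), and three vertices of $Y$ lie in distinct branches. These three vertices determine $B$. Hence $|Z_A|\le t^4$.
\end{proof}

\medskip\noindent\textbf{The decomposition.}
We use the flat wall theorem in the form and terminology of~\cite{KTW}. There is $z=z(h)$ such that, for every $r$, each sufficiently large wall either grasps a $K_h$-minor or has an $r$-subwall which is flat after deleting a set $Z$ of at most $z$ vertices. In the first case, each branch set contains $h$ intersections of a row with a column, using distinct rows and distinct columns.

In a flat wall, we only consider subwalls far from its perimeter. The \emph{interior} of such a subwall is the component of $G-Z$ minus its perimeter that contains the rest of the subwall. Its \emph{compass} is induced by its interior and perimeter. Flatness means planarity up to parts attached at no more than three vertices, and it has two standard consequences.
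\begin{itemize}
\item[(F1)] The interior of a subwall contains no vertex of the wall outside that subwall. Thus disjoint subwalls have disjoint compasses, and nested subwalls have nested interiors.
\item[(F2)] If $W''$ is surrounded by five concentric cycles of $W'$ and has a non-planar compass, then the interior of $W'$ contains a non-empty set with at most three neighbors in $G-Z$.
\end{itemize}

Let $w$ be the bound of Lemma~\ref{lem:pendant}(2) for sets of size at most $z+2t^2$. Consider families of disjoint, pairwise non-adjacent bipartite sets $P\subseteq V(G)\setminus Y$ with $|N(P)|\le w$. Fix one, $\mathcal P$, covering as many vertices as possible.

\begin{lemma}\label{lem:cover}
If $|X|\le z+2t^2$, then a bipartite block of $G-X$ has at most $w^2+2w$ uncovered vertices.
\end{lemma}
\begin{proof}
Otherwise Lemma~\ref{lem:pendant}(2) gives a bipartite set $P\subseteq V(G)\setminus Y$ with $|N(P)|\le w$ and more than $w^2+w$ uncovered vertices. For any set $Q$ we have $N(P\setminus N[Q])\subseteq(N(P)\setminus Q)\cup(N(Q)\cap P)$. By symmetry,
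\[
|N(P\setminus N[Q])|+|N(Q\setminus N[P])|\le|N(P)|+|N(Q)|.
\]
While some $Q\in\mathcal P$ meets $N(P)$ and satisfies $|N(P\setminus N[Q])|\le w$, replace $P$ by $P\setminus N[Q]$. Each such $Q$ meets the original $N(P)$ and is used once. So $P$ loses at most $w^2$ uncovered vertices.

Now replace each $Q\in\mathcal P$ by $Q\setminus N[P]$, and add $P$. Each new set has at most $w$ neighbors. This follows from the inequality if $Q$ meets $N(P)$; otherwise we have only removed components of $Q$. At most $w$ vertices cease to be covered, contrary to maximality.
\end{proof}

A \emph{piece} is a component of a member of $\mathcal P$ with more than $\kappa_0w$ vertices. Call the vertices of $Y$, and those of $N[P]$ for all pieces $P$, \emph{marked}. Obtain $G^+$ from $G$ by contracting each piece to a marked vertex, making $Y$ a clique, and adding a new clique $K$ of size $t$ complete to all marked vertices. Let $F_n$ be the $n\times n$ grid together with $t-3$ vertices complete to it.

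\begin{lemma}\label{lem:apex}
For some bounded $n$, the graph $G^+$ has no $F_n$-minor.
\end{lemma}
\begin{proof}
Suppose it has one with $n$ large, and pass to a subgrid whose branch sets avoid $K$. After restoring the pieces, these branch sets become connected sets of $G$, called \emph{cells}. They yield a large wall, with one cell for each vertex of the underlying elementary wall. A piece meets at most one cell. So every cycle through many cells contains an uncovered vertex.

Suppose the wall grasps a $K_h$-minor, and take $X$ from Lemma~\ref{lem:geelen}(2). The cycles formed by rows and columns avoiding $X$ lie in one block of $G-X$. This block meets every branch set, so it is bipartite. This contradicts Lemma~\ref{lem:cover}.

Hence there is a large flat subwall in $G-Z$, where $|Z|\le z$. We may assume its compass avoids $Y$. A subwall \emph{sees} the vertices of $Z$ adjacent to its interior. Pass repeatedly to a much smaller subwall that sees fewer vertices. After at most $z$ steps we have a wall $W_0$ and a number $r$ such that $W_0$ and all its $r$-subwalls see the same set $A'$. We can arrange that $r$ is large compared with $\kappa_0w$, and $W_0$ is large compared with $r$.

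Call a subwall \emph{even} if the block of its compass containing it is bipartite. Take many disjoint subwalls of $W_0$, all large compared with $r$, arranged in a grid. Suppose that $|A'|\ge t-4$ and none of them is even. Since $K_4$ is planar, we can route four disjoint trees through this grid, and join any two among these trees and $t-4$ vertices of $A'$ by internally disjoint paths. We let each path cross a subwall of its own, and use a further subwall for each end in $A'$. Rerouting in the crossed subwalls turns all the paths into links, and $(\ast)$ gives a contradiction. So we may choose one of the subwalls, $W_1$, which is even if $|A'|\ge t-4$.

\smallskip
\emph{Case 1: $|A'|\ge t-3$.} Fix $A\subseteq A'$ of size $t-3$. Take a central subwall $W_2$ of $W_1$, large compared with $r$ and surrounded by many concentric cycles. In its compass choose a cycle $D_0$ near the right side, and many disjoint trees $T_i$ in separate horizontal bands, avoiding $D_0$. We require that $T_i$ contains a vertex $s_i$ where a row leaves $W_2$ to the left, that it is adjacent to every $a\in A$, and that the trees have edges to distinct vertices of $D_0$. Keep $2t^2+2$ trees such that all $s_i$ lie on the same side of the bipartition, and such that the parity of the distance in $T_i$ from $s_i$ to a chosen neighbor of $a$ depends only on $a$.

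Delete from $G$ the set $A'$ and the compass of $W_2$, except for the vertices $s_i$. Apply Lemma~\ref{lem:geelen}(1) to the set of these vertices, with $k=t^2$.

Suppose we get $t^2$ disjoint odd paths. We may assume they have no $s_i$ as an inner vertex. Each path, with the two trees at its ends, forms a tree in which every $a\in A$ has neighbors of both colors. Close the first path to an odd cycle through its two trees and an arc of $D_0$. One of the two arcs is adjacent to three of the other new trees. Split the cycle into three paths, each joined to one of these trees, and color them so that the three connecting edges are monochromatic. The remaining trees provide links between the vertices of $A$, and $(\ast)$ gives a contradiction.

So a set $X$ of size less than $2t^2$ meets all the odd paths. At least two of the rows running left from the vertices $s_i$ avoid $X$. Hence the concentric cycles avoiding $X$ lie in one block of $G-(A'\cup X)$, which is non-bipartite by Lemma~\ref{lem:cover}. Let $D$ be one of these cycles. The block contains a path $R$, meeting $D$ only in its ends, such that $D\cup R$ is non-bipartite. Since $W_1$ is even, $R$ avoids the interior of the subwall bounded by $D$. Now $D\cup R$ and the two rows contain an odd path between two vertices $s_i$ which avoids $X$, a contradiction.

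\smallskip
\emph{Case 2: $|A'|\le t-4$.} Let $W_2$ be a central $r$-subwall of $W_1$. Each of the $t-3$ non-grid branch sets avoids the wall and is adjacent to cells both in the interior of $W_2$ and outside its compass. It can leave this interior only through $A'$, or from a marked vertex to $K$. Hence the interior contains a vertex of $N[P]$ for some piece $P$.

Every connected set that meets $N[P]$ and two cells also meets $N(P)$. So $N[P]$ meets at most $w$ disjoint compasses, and at most $w$ concentric cycles. It follows that $P\cap A'=\emptyset$, and that $P$ lies in the interior of a subwall $W_3$ surrounded by five concentric cycles of $W_1$.

The compass of $W_3$ is planar. Otherwise (F2) and Lemma~\ref{lem:red}(1) give $|A'|=t-4$ and a set in the interior of $W_1$ with exactly $t-1$ neighbors, three of them in the compass. That compass is $2$-connected by Lemma~\ref{lem:red}(1), and hence bipartite, contrary to Lemma~\ref{lem:red}(2).

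By Lemma~\ref{lem:island}, $P$ contains an island of this planar graph of size at most $\kappa_0\le c$. In $G$, each of its vertices has at most $3+|A'|\le t-1$ neighbors outside it. This contradicts Lemma~\ref{lem:red}(3).
\end{proof}

Deleting $t-3$ vertices makes $F_n$ planar. By the structure theorem of Dvo\v r\'ak and Thomas~\cite{DT}, $G^+$ is therefore a clique-sum, along a tree, of graphs $G_i$ of the following form. Each consists of boundedly many apex vertices, a graph $\Sigma_i$ embedded in a surface of bounded Euler genus, and boundedly many vortices of bounded depth. Every triangle of $\Sigma_i$ bounds a $2$-cell face. At most $t-4$ apex vertices, called \emph{major}, have a neighbor in $\Sigma_i$ outside the vortices.

If $\Sigma_i$ contains $K_4$, then $\Sigma_i=K_4$ and $G_i$ is bounded; we then regard all its vertices as apex vertices. So a clique containing a vertex of $\Sigma_i$ outside the vortices consists of at most three vertices of $\Sigma_i$ and at most $t-4$ major vertices.

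Root the tree at a summand containing $K\cup Y$. In $\Sigma_i$, let $V_0$ consist of the vertices lying in a vortex or in the parent of $G_i$, and let $V_1$ be the neighborhood of $V_0$ in $\Sigma_i$. The other vertices of $\Sigma_i$ are \emph{deep}. A vertex can lie in $\Sigma_i-V_0$ only in the highest summand containing it.

Cut each tree edge whose clique $Y_0$ contains a deep vertex of the parent. Let $D(Y_0)$ be the set of vertices occurring only below the cut edges with clique $Y_0$. We discard these subtrees if $D(Y_0)$ is empty. For marked $v$, the clique $K\cup\{v\}$ shows that the highest summand containing $v$ also contains $K$. Hence no vertex of $K$ and no marked vertex is deep or lies in $D(Y_0)$. By Lemma~\ref{lem:red}(1), $Y_0=N_G(D(Y_0))$, and $Y_0$ consists of $t-4$ major vertices and a triangle of $\Sigma_i-V_0$.

The \emph{curtain with root set $Y_0$} consists of the components of the cut tree directly below the cut edges with clique $Y_0$. The component containing the root is also a curtain, with root set $Y_0:=Y$.

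Fix a curtain. In each of its graphs $\Sigma_i$, delete the edges at deep vertices that are not in $G$. Then repeatedly delete islands of the current $\Sigma_i$ that consist of at most $\kappa$ deep vertices, where $\kappa$ comes from Lemma~\ref{lem:island}. Afterwards,
\begin{equation}\label{iso}
|\Omega|\le\kappa|N_{\Sigma_i}(\Omega)|\quad\text{for every set $\Omega$ of deep vertices of $\Sigma_i$.}
\end{equation}
Let $\Gamma$ be the subgraph of $G$ induced by the remaining vertices of the curtain, with pieces restored and $K$ omitted. The \emph{layer} $V_j$ of $\Sigma_i$ consists of the vertices at distance $j$ from $V_0$. By \eqref{iso}, the layers cover $\Sigma_i$. A \emph{lake} is a component of $\Sigma_i-(V_0\cup V_1)$, and its \emph{bottom} consists of its vertices in layers $j\ge4$. The neighbors of a lake in $\Gamma$ lie in $V_1$ or are major.

\begin{lemma}\label{lem:strands}
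Each bottom can be partitioned into sets, called \emph{strands}, with boundedly many vertices in each layer, such that the following hold.
\begin{enumerate}
\item Identifying each piece and each strand of $\Gamma$ to one vertex gives a graph $\Gamma^*$ of bounded treewidth.
\item Any two vertices of $\Sigma_i-V_0$ have boundedly many common deep neighbors in $\Sigma_i$.
\item If each of $p\neq q$ is a strand or a vertex of $V_3$ in $\Sigma_i$, then boundedly many strands are adjacent to both.
\end{enumerate}
\end{lemma}
\begin{proof}
In $\Sigma_i$, join consecutive boundary vertices of each vortex and add a vertex $\rho$ complete to $V_0$. The resulting connected graph has bounded Euler genus $g$. We use a standard fact (see~\cite{MT}): if two vertices of such a graph have many common neighbors, then two of the resulting paths bound a disc which contains many of the others and avoids $\rho$. In (2), such a disc has only deep vertices inside, so \eqref{iso} proves the claim.

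Next, let $\Omega$ be a set of deep vertices whose neighborhood in $\Sigma_i$ has at most $\mu$ vertices in each layer, with $\mu$ bounded. We claim that $m:=\max_j|\Omega\cap V_j|$ is bounded. Let $s_j$ count the vertices of $\Omega$ within $j$ layers of a layer attaining $m$. By \eqref{iso},
\[
s_j\le\kappa\bigl((2j+3)\mu+s_{j+1}-s_j\bigr).
\]
Choose $\ell$ with $(1+\frac1{2\kappa})^\ell>2\ell+1$. If $m\ge2\kappa(2\ell+3)\mu$, then $s_{j+1}\ge(1+\frac1{2\kappa})s_j$ for all $j<\ell$. This contradicts $s_\ell\le(2\ell+1)m$ and proves the claim.

By~\cite{DJMMUW}, a connected graph of Euler genus $g$ has a partition into connected sets, each with at most $\max\{2g,1\}$ vertices in every layer of a given breadth-first layering, whose quotient has treewidth at most $9$. Apply this with root $\rho$. Split each part into its single vertices outside the bottoms and its components inside the bottoms. Each such component is the whole part or meets $V_4$, so the new quotient still has bounded treewidth.

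In this quotient, choose disjoint, pairwise non-adjacent connected sets of bottom parts, each with at most four neighbors. Call them \emph{pockets}, and choose them so that contracting them leaves as few vertices as possible. Contract them. Finally, whenever at least five bottom parts of one lake have the same neighborhood of size two, merge all of them. The resulting bottom parts are the strands. By the claim, they have boundedly many vertices in each layer.

The last two operations do not increase the treewidth. It stays bounded when we restore the vortices (see~\cite{DT}) and apex vertices. The clique-sums within the curtain involve no deep vertex, so (1) follows.

For (3), boundedly many strands have neighborhood exactly $\{p,q\}$ in the quotient. This follows from the merging if $p$ or $q$ is a strand, and from \eqref{iso} otherwise. Suppose many other strands are adjacent to both. Then $p,q$ are not pockets. Before the merging, we find nine such strands $b_1,\ldots,b_9$ in this order in a disc bounded by $pb_1qb_9$ and avoiding $\rho$. Only bottom parts lie inside this disc.

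If $b_2$ is not a pocket, let $S:=\{b_2\}$. Otherwise $b_2$ has at most one neighbor other than $p,q$ on some side of the path $pb_2q$, and we let $S$ be the set of such neighbors on that side. Define $S'$ likewise for $b_8$. The set $\{p,q\}\cup S\cup S'$ has size at most four and contains no pocket. After deleting it, the component containing $b_5$ lies in the disc and has at least two vertices. Making this component a pocket contradicts minimality.
\end{proof}

\medskip\noindent\textbf{The coloring.}
We now color one curtain at a time.

\begin{lemma}\label{lem:curtain}
Every coloring $Y_0\to[t]$ extends to a $t$-coloring of the vertices of $G$ in the curtain with bounded clustering, such that the following holds for some bounded set $X_0$ disjoint from $Y_0$. All vertices of $X_0$ have one color $\alpha$, and no edge leaving $Y_0\cup X_0$ is monochromatic. If $Y_0$ has $t-1$ distinct colors, then $\alpha$ can be any prescribed one of them. Otherwise $\alpha$ does not occur on $Y_0$.
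\end{lemma}
\begin{proof}
Rename the colors so that $t$ does not occur on $Y_0$, and choose $\alpha\in[t-1]$ as required.

We use two facts about tree-decompositions. If a family of connected sets has no $m$ disjoint members, then fewer than $m$ bags meet all of them. Also, any $m$ nodes lie in a \emph{closed} set of at most $2m$ nodes, meaning that each component of the remaining forest has at most two neighbors in it.

\smallskip
\emph{Step 1: Splitting off bipartite sets.} Take a tree-decomposition of $\Gamma^*$ of bounded width. In each bag, replace every piece $P$ by $N[P]$. For each lake met by the bag, include its whole bottom and its major neighbors. This gives a tree-decomposition of $\Gamma$. Call a vertex \emph{ordinary} if it lies in no piece and no bottom. Each bag has at most $k$ ordinary vertices, with $k$ bounded.

We recursively \emph{place} vertices and \emph{open} lakes. A \emph{state} is a set $C\subseteq V(\Gamma)$, together with a set $Z(C)$ of at most $2k+t$ placed vertices containing all placed neighbors of $C$. The set $Z(C)$ is partitioned into \emph{units}. A vertex of $C$ is \emph{heavy} if it is adjacent to at least $t-2$ units. We maintain:

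\smallskip
$(\star)$ \emph{$C$ contains fewer than $(2k+t)^2t^2$ disjoint odd paths with heavy ends.}
\smallskip

Initially $Y_0$ is placed, $C=V(\Gamma)\setminus Y_0$, and the units are the single vertices of $Z(C)=Y_0$. If $(\star)$ failed, then by Lemma~\ref{lem:pairs} we would have $|Y_0|=t-1$, and Lemma~\ref{lem:block} would apply with $Y_0=A\cup\{x,x'\}$. For the resulting block $B$, the branch at any vertex of $D(Y_0)$ stays in $D(Y_0)$ and so avoids $Y$. Hence $\partial B$ avoids $D(Y_0)$, and $B$ contains $x$ and a component of $D(Y_0)$ adjacent to $x$. This contradicts Lemma~\ref{lem:red}(2).

To process a non-empty state $C$, use Lemma~\ref{lem:geelen}(1) to find a bounded set $O\subseteq C$ meeting all odd paths in $C$ with heavy ends. By Lemmas~\ref{lem:hubs} and~\ref{lem:block}(3), there is a bounded closed set of nodes such that the union $S$ of their bags
\begin{itemize}
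\item contains $O$ and at least one vertex of $C$,
\item contains $Z_A\cap C$ for every $A\subseteq Z(C)$ of size $t-3$, and
\item meets every connected non-bipartite subset of $C$ with at least $t-2$ neighbors in $Z(C)$.
\end{itemize}
Let $X(C)$ consist of the ordinary vertices of $C\cap S$ and the vertices of $O$ lying in pieces. Place this bounded set, and open all lakes meeting $C\cap S$. Delete from $C$ the set $X(C)$ and the bottoms of the opened lakes. Each remaining component avoids $O$, and it either lies in a piece or avoids $S$.

Declare the bipartite components \emph{finished}. In each of them all heavy vertices lie on one side, which we call \emph{left}. The other side is \emph{right}.

A non-bipartite component $C'$ has at most $2k$ neighbors in $X(C)$, and its set $A$ of neighbors in $Z(C)$ has size at most $t-3$. It becomes a state, whose units are the single vertices of $A$ and the set $N(C')\cap X(C)$. If $(\star)$ failed for $C'$, Lemma~\ref{lem:block} would give a bipartite block of $G-A$ meeting $C'$. As $C'$ avoids $Z_A$, it would lie in this block, which is impossible.

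The recursion terminates. Let $X_0$ be the set placed in the first step. An unopened lake is never split, so all major neighbors of a lake are placed by the time it is opened. Vertices of a given piece are placed in at most one step. Distinct finished sets are non-adjacent, and each has boundedly many placed neighbors.

\smallskip
\emph{Step 2: An auxiliary graph.} A right vertex is \emph{kept} if it lies in an opened lake, and \emph{free} otherwise. Tie two vertices of the same set $X(C)$ if they have a common free neighbor. The ties generate a partition of the placed vertices into \emph{classes} of bounded size. Placed vertices of $V_3$ have no free neighbor, so they form singleton classes. A free vertex is not heavy. Hence it is adjacent only to left vertices and to at most $t-2$ classes.

Let $J$ be the graph whose vertices are the classes, the kept vertices and the strands of opened lakes, with adjacency inherited from $\Gamma$. Each class, together with the adjacent finished sets, has a connected image in $\Gamma^*$. By the last paragraph of Step~1, each vertex of $\Gamma^*$ lies in boundedly many of these images. So $J$ has bounded treewidth. For a strand $v$, let $M(v)$ be the set of at most $t-4$ classes containing its major neighbors. Fix a tree-decomposition of $J$ of bounded width in which every bag containing a strand $v$ contains $M(v)$.

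We claim that any $t-2$ vertices of $J$ have boundedly many common neighbors that are not strands. A common neighbor which is a single deep vertex is adjacent to at least two of them through edges of its $\Sigma_i$. Classes are bounded, and strands have boundedly many vertices in $V_4$. So Lemma~\ref{lem:strands}(2) bounds the number of such neighbors.

The other common neighbors are classes avoiding $V_3$. A strand is adjacent to at most $t-4$ of these, and a kept vertex to boundedly many. It thus suffices to bound the number of states $C$ for which $X(C)$ is adjacent to each of $t-2$ given placed vertices. If one of these vertices is placed at $C$ or at a later state $C'$, then $C$ is its state or $X(C)$ meets $Z(C')$. This leaves boundedly many choices. Otherwise all of them lie in $Z(C)$. Unless $C$ is the first state, one of them was then placed at the parent of $C$. There are at most $t-2$ such parents, and each has boundedly many such children by Lemma~\ref{lem:hubs}. This proves the claim.

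\smallskip
\emph{Step 3: Coloring $J$ with $[t-1]$.} Color $X_0$ with $\alpha$, and let $Z_0$ be the set of classes in $Y_0\cup X_0$. Every other class has at most $t-3$ neighbors in $Y_0$. The neighbors in $Y_0$ of a kept vertex or a strand are major.

A vertex $v$ of $J$ is \emph{critical} for $Z\subseteq V(J)$ if it is a strand with at least two neighbors in $Z\setminus M(v)$, or a non-strand with at least $t-2$ neighbors in $Z$. By Step~2 and Lemma~\ref{lem:strands}(3), a bounded set has boundedly many critical vertices.

We process uncolored sets $U$, starting with $V(J)\setminus Z_0$ at depth $0$. Choose a bounded closed set of nodes whose bags contain $N_J(U)$, all vertices of $U$ critical for $N_J(U)$, and at least one vertex of $U$. Let $T(U)$ be the part of $U$ in these bags. The neighborhood of each component of $U\setminus T(U)$ lies in two bags. These components are processed at the next depth.

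Color $T(U)$, taking the strands last. Each strand $v$ avoids the colors of $M(v)$, which is already colored. In addition:
\begin{itemize}
\item At depth $0$, each vertex avoids the colors of its neighbors in $Z_0$.
\item At depth $d\ge1$, each vertex avoids the color congruent to $d$ modulo $t-1$. If it is not critical for $N_J(U)$, it also avoids the colors of its neighbors in $N_J(U)$. Otherwise it avoids those of its neighbors in $N_J(U^-)$, where $U^-$ is the parent of $U$. It is not critical for the latter set.
\end{itemize}
At most $t-2$ colors are forbidden in each case, and no edge leaving $Z_0$ is monochromatic.

A monochromatic edge between different sets $T(\cdot)$ joins some $T(U^-)$ to a vertex at the next depth that is critical for $N_J(U^-)\cup T(U^-)$. So each of these sets has monochromatic edges to boundedly many others. A monochromatic component meets at most $t$ consecutive depths. Hence the clustering is bounded.

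\smallskip
\emph{Step 4: Coloring the curtain.} Transfer the coloring of $J$ to $\Gamma$. Give color $t$ to all left vertices, which form an independent set. Give each free vertex a color of $[t-1]$ missing on its neighbors. Then, in the opened lakes, recolor with $t$ every vertex of color $a$ lying in a layer $V_j$ with $j\ge5$ and $j\equiv2a\pmod{2t}$.

A non-trivial component of a color in $[t-1]$ lies in boundedly many vertices of $J$. No strand has the color of a major neighbor, so the component meets boundedly many layers of each strand. Hence it is bounded.

A recolored vertex is adjacent to no left vertex, since its neighbors lie in the same bottom or are placed. Adjacent recolored vertices lie in the same layer and had the same color. So the components of color $t$ are bounded too.

Finally, restore the deleted islands in reverse order. Each vertex of an island has at most $3+(t-4)$ previously colored neighbors outside it, and we give it a color missing on them.
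\end{proof}

\begin{proof}[Proof of Theorems~\ref{thm:ext} and~\ref{thm:main}]
Color the curtains from the root downwards using Lemma~\ref{lem:curtain}. Since $|Y|\le t-2$, no edge leaving $Y$ in the first curtain is monochromatic.

Suppose a curtain has been colored, with sets $Y_0$ and $X_0$. Order the vertices of each of its original graphs $\Sigma_i$ so that those in $X_0$ come first and each vertex has boundedly many earlier neighbors. This is possible because the genus and $|X_0|$ are bounded.

Let $Y_0'$ be the root set of a child curtain. If $Y_0'$ has at most $t-2$ colors, coloring the child enlarges no existing monochromatic component. Otherwise, let $y$ be the last vertex of the triangle of $\Sigma_i-V_0$ in $Y_0'$, and prescribe its color as $\alpha$ for the child. Then $y\notin Y_0$. Also $y\notin X_0$, because $X_0$ is monochromatic. Only the component of $y$ can grow, and it gains at most the bounded set $X_0'$ of the child.

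Each vertex is chosen as $y$ for boundedly many root sets. Moreover, no vertex of $Y_0'\cup X_0'$ is chosen in the child curtain or below it. Hence every monochromatic component of $G-Y$ consists of a bounded set from one curtain, with boundedly many further vertices attached at each of its vertices. No edge leaving $Y$ is monochromatic.

Choosing $c$ to be at least $\kappa_0$ and at least the resulting bound contradicts the choice of $(G,Y)$. This proves Theorem~\ref{thm:ext}, and with it Theorem~\ref{thm:main}.
\end{proof}

\end{document}
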